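\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\OO{{\mathcal O}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\I{{\mathcal I}}
\def\M{{\mathcal M}}
\def\T{{\mathcal T}}
\def\V{{\mathbb V}}
\def\hA{{\widehat A}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{introdefinition}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Generic vanishing for syzygies of irregular varieties]
{Generic vanishing for syzygies of irregular varieties, with application to Max Noether's theorem}
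\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a generic vanishing theorem for the syzygies of a smooth complex variety relative to a finite morphism to an abelian variety. We deduce a form of Max Noether's theorem valid in every dimension: on a variety of general type with finite Albanese map, each pluricanonical form of weight at least four is a sum of products of paracanonical forms. Such a variety also has abelian \'etale covers with very ample canonical bundle and with canonical ring generated in degrees at most three. Further applications extend Pareschi's theorem on syzygies of abelian varieties, with the same bound, to all smooth varieties with finite Albanese map, and show that the syzygy bundles of branched coverings of abelian varieties and projective spaces are nef.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation: generation, multiplication maps, and the dimension}
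The ground field is $\mathbb C$. Let $X$ be a smooth projective variety of dimension $n\geq1$ and let
\[
a:X\longrightarrow A
\]
be a finite morphism, not necessarily surjective, to an abelian variety. We write $P_\alpha$ for the line bundle given by a point $\alpha$ of $\hA=\mathrm{Pic}^0A$, and also for its pullback to $X$.

Linear series on such varieties often obey bounds in which $n$ does not appear. The usual explanation has two steps. First, the direct images of adjoint line bundles are \emph{GV} (Green--Lazarsfeld \cite{GL}, Hacon \cite{Ha}). For a sheaf or a complex $\F$ on $A$ this means that
\begin{equation}\label{codim}
\codim\{\alpha\in\hA\mid H^j(\F\otimes P_\alpha)\ne0\}\ge j\qquad\text{for all }j>0.
\end{equation}
Second, under suitable hypotheses a GV sheaf is generated by the sections of its twists. This was proved for M-regular sheaves by Pareschi and Popa \cite{PP1}, and Pareschi \cite{P2} extended it through the notion of generation by a set of subvarieties of $\hA$.

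The method answers questions about base points and separation of points. Multiplication maps and syzygies are less well understood. The closest results are the following.

\smallskip
\noindent{\bf (i)} \emph{Abelian varieties.} If $L$ is ample on $A$, then $L^{p+3}$ has Green's property $N_p$. This is Lazarsfeld's conjecture, proved by Pareschi \cite{P1} after work of Kempf. Caucci \cite{Ca} refined it using the threshold introduced in \cite{JP}. These proofs use translations of $A$, which do not act on $X$.

\noindent{\bf (ii)} \emph{Arbitrary varieties.} If $H$ is ample and globally generated, then $K_X+(n+1+p)H$ has property $N_p$. This is due to Ein and Lazarsfeld \cite{EL1} for very ample $H$, and to Bangere and Lacini \cite{BL} in general. The bounds it gives for canonical rings grow with $n$.
\smallskip

In this paper we show that generic vanishing extends from adjoint bundles to their syzygies, and we deduce results on canonical rings which are independent of the dimension.

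\subsection{Generic vanishing for syzygies}
Pullbacks, direct images and tensor operations on complexes are always derived.

\begin{introdefinition}
The \emph{relative kernel complex} of a line bundle $N$ on $X$ is defined by the triangle
\[
\M_N\longrightarrow a^*a_*N\longrightarrow N\longrightarrow\M_N[1].
\]
\end{introdefinition}

If $a$ is surjective, $\M_N$ is a vector bundle. In general its exterior powers control the syzygies of the $\OO_A$-algebra $\OO_A\oplus\bigoplus_{q\ge1}a_*N^q$.

\begin{theoremalpha}[Generic vanishing]\label{A}
If $N-K_X$ is nef, then $a_*(\Lambda^i\M_N\otimes N^q)$ is GV for all $i\ge0$ and $q\ge1$ \emph{(Theorem \ref{main})}.
\end{theoremalpha}

The case $i=0$, $q=1$, $N=\omega_X$ is the theorem of Green and Lazarsfeld. Note that no additional positivity is required as $i$ grows.

The main input is the theorem of Bangere and Lacini. We extract from it a regularity bound which is uniform over all the covers
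\begin{equation}\label{tower}
X_k=X\times_{A,\mu_k}A,
\end{equation}
where $\mu_k$ is multiplication by $k$. Descending to $X$ divides the bound by $k^2$, so the dimension disappears in the limit. This use of the covers $X_k$ goes back to Pardini \cite{Pd} and Debarre \cite{De}.

\subsection{Max Noether's theorem in arbitrary dimension}
Noether's theorem says that the pluricanonical forms of a non-hyperelliptic curve are polynomials in its canonical forms. Once paracanonical forms are allowed, the following holds with no exceptional varieties.

\begin{theoremalpha}[Noether's theorem]\label{B}
Assume that $X$ is of general type. For every $m\ge4$ and every $\beta\in\hA$, the multiplication map
\[
\bigoplus_{\alpha_1+\dots+\alpha_m=\beta}
H^0(\omega_X\otimes P_{\alpha_1})\otimes\cdots\otimes H^0(\omega_X\otimes P_{\alpha_m})
\longrightarrow H^0(\omega_X^m\otimes P_\beta)
\]
is surjective. For $m=2,3$ it is surjective for general $\beta$. In both cases, if $\beta$ is a torsion point, then torsion points $\alpha_i$ suffice.
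\end{theoremalpha}

In particular, for $m\geq4$ every $m$-canonical form on $X$ becomes a polynomial in canonical forms on some $X_k$. Both smoothness and finiteness are needed (Example \ref{EL}). General points $\alpha_i$ do not suffice, as one sees already for double covers of $A$. This is why the proof uses generation by subvarieties in the sense of \cite{P2}.

\subsection{Canonical embeddings of abelian covers}
When $a$ is the Albanese map, the $X_k$ are connected abelian \'etale covers of $X$. Di Cerbo and Lombardi \cite{DL} showed that adjoint bundles $K_X+L$, with $L$ ample, separate jets of high order on suitable covers of this kind. Their argument by Seshadri constants does not apply to $K_X$ itself.

\begin{theoremalpha}[Canonical embeddings]\label{C}
Let $X$ be of general type with finite Albanese map. For all sufficiently divisible $k$:

\noindent (a) the canonical bundle of $X_k$ is very ample;

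\noindent (b) the canonical ring of $X_k$ is generated in degrees at most $3$.

\noindent Moreover there is an $\epsilon>0$ such that $\omega_{X_k}^2$ has property $N_p$ whenever $p+2<\epsilon k^2$.
\end{theoremalpha}

For (a) we also prove that $\omega_X$ is continuously globally generated (Proposition \ref{CGG}). We do not know whether the constants $4$ and $3$ in Theorems \ref{B} and \ref{C} can be lowered. Nor do we obtain a universal bound for the degrees of generators of the canonical ring of $X$ itself, without twists or covers.

\subsection{Property $N_p$}
For a polarization $\ell$ on $A$, let $\beta(\ell)$ be the basepoint-freeness threshold of Jiang and Pareschi. It is the infimum of the rational numbers $b$ such that $\I_0\langle b\ell\rangle$ is GV, where $\I_0$ is the ideal of the origin. One has $\beta(\ell)\le1$ (\cite{JP}, \cite{Ca}).

\begin{theoremalpha}[Syzygies]\label{D}
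Let $L$ be a line bundle on $X$. If $L-K_X-t\,a^*\ell$ is nef for some rational $t>(p+2)\beta(\ell)$, then $L$ has property $N_p$. In particular, $\omega_X\otimes B\otimes a^*L_0^{p+3}$ has property $N_p$ for every nef line bundle $B$ on $X$ and every ample line bundle $L_0$ on $A$.
\end{theoremalpha}

For $X=A$ these are the results recalled in {\bf (i)}. Elliptic curves show that the bound is sharp.

\subsection{Positivity of the syzygy bundles of a covering}
Let $f:X\to Y$ be a finite surjective morphism of smooth varieties. Put $\omega=\omega_{X/Y}$ and $E=f_*\omega$. For $i\geq1$, the $i$-th bundle of linear syzygies of $X\subset\mathbb P(E)$ is
\[
\mathcal S_i=\ker\bigl(\Lambda^iE\otimes E\to\Lambda^{i-1}E\otimes f_*\omega^2\bigr)\big/\Lambda^{i+1}E .
\]
Thus $\mathcal S_1$ is the bundle of quadrics containing the fibres. The bundle $E$ is nef when $Y$ is a projective space (Lazarsfeld, see \cite[\S6.3.D]{La}) or an abelian variety (Peternell--Sommese \cite{PS}). The same holds for all its syzygy bundles.

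\begin{theoremalpha}[Syzygy bundles]\label{E}
If $Y$ is an abelian variety, all the $\mathcal S_i$ are GV. If $Y$ is an abelian variety or a projective space, they are nef.
\end{theoremalpha}

\section{GV complexes on abelian varieties}

The facts in this section are known for sheaves (\cite{Ha}, \cite{PP2}, \cite{PP3}, \cite{JP}). We need them for complexes, so we include proofs.

\subsection{Generalities}
Let $g=\dim A$, and let $\Phi:D^b(A)\to D^b(\hA)$ be the Fourier--Mukai equivalence given by the Poincar\'e bundle \cite{Mu}. We set $\T(\F)=\Phi(\F)^\vee$. This is a contravariant equivalence, and
\[
\T(k(0))=\OO_{\hA},\qquad \T(P_\alpha^{-1})=k(\alpha).
\]
On GV sheaves it is the transform denoted $\T$ in \cite{P2}. Mukai's theorem gives
\begin{equation}\label{parseval}
H^j(A,\F\otimes\G)\cong H^{j+g}\bigl(\hA,\Phi(\F)\otimes(-1)^*\Phi(\G)\bigr).
\end{equation}

We say that a complex $\F$ is \emph{IT(0)} if $H^j(\F\otimes P_\alpha)=0$ for all $j>0$ and all $\alpha$. No condition is imposed in negative degrees. By base change, this is equivalent to $\Phi(\F)\in D^{\le0}$. Hence, by \eqref{parseval}, \emph{a tensor product of IT(0) complexes is IT(0)}. The property is also preserved by $\mu_k^*$, because $\mu_{k*}P_\alpha$ is a direct sum of line bundles $P_\beta$.

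It is convenient to take a form of Hacon's criterion as the definition of GV. Lemma \ref{formal}(f) recovers \eqref{codim}.

\begin{definition}\label{defGV}
Let $\F\in D^b(A)$ and $\xi\in\NS(A)_{\mathbb Q}$. We say that $\F\langle\xi\rangle$ is \emph{GV} if
\[
H^j(\mu_k^*\F\otimes L)=0
\]
for all $j>0$, all $k\ge1$, and all line bundles $L$ such that $c_1(L)-k^2\xi$ is ample.
\end{definition}

A complex $\G$ is a direct summand of $\mu_{l*}\mu_l^*\G$. So each of these vanishings may be checked after a further pullback.

\begin{lemma}\label{formal}
(a) For fixed $\xi$, the GV condition is preserved by extensions, direct summands and the shift $[1]$. For fixed $\F$, it is a closed condition on $\xi$, preserved by adding nef classes.

\noindent(b) For any $k$ and any line bundle $L$, $\F\langle\xi\rangle$ is GV if and only if $(\mu_k^*\F\otimes L)\langle k^2\xi-c_1(L)\rangle$ is GV.

\noindent(c) An IT(0) complex is GV. If $\F\langle-\xi\rangle$ is GV for some ample $\xi$, then $\F$ is IT(0).

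\noindent(d) If $\F\langle\xi\rangle$ and $\G\langle\eta\rangle$ are GV, so is $(\F\otimes\G)\langle\xi+\eta\rangle$.

\noindent(e) Let $\pi:A\times A\to A$ be a projection or the difference map. If $\F\langle\xi\rangle$ is GV, so is $\pi^*\F\langle\pi^*\xi\rangle$.

\noindent(f) A GV complex satisfies \eqref{codim}.
\end{lemma}

\begin{proof}
Parts (a) and (b), and the second assertion of (c), follow from the definition and the remark after it. The first assertion of (c) holds because ample line bundles are IT(0).

(d) Write $c_1(L)=k^2(\xi+\eta+2\zeta)$ with $\zeta$ ample. After a further pullback, $L=L_1\otimes L_2$ with $c_1(L_1)=k^2(\xi+\zeta)$. Then $\mu_k^*\F\otimes L_1$ and $\mu_k^*\G\otimes L_2$ are IT(0), and so is their tensor product.

(e) Using an automorphism of $A\times A$ and (b), we may assume that $\pi=p_1$ and $\xi=0$. For $L$ ample, $(\mu_k^*\F\otimes L)\boxtimes L$ is IT(0) by the K\"unneth formula. Hence $p_1^*\F\langle c_1(L\boxtimes L)/k^2\rangle$ is GV. Now let $k\to\infty$.

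(f) Let $L$ be ample on $\hA$. By \cite[Proposition 3.11]{Mu} there is a vector bundle $G$ with $(-1)^*\Phi(G)=L^{-1}$, and some $\mu_k^*G$ is a direct sum of ample line bundles. So $H^j(\F\otimes G)=0$ for $j>0$. By \eqref{parseval} and Serre duality, $H^{-j}(\T(\F)\otimes L)=0$. Taking $L$ sufficiently ample gives $\T(\F)\in D^{\ge0}$. Therefore the $j$-th cohomology sheaf of $\Phi(\F)=\T(\F)^\vee$ is supported in codimension at least $j$, and base change gives \eqref{codim}.
\end{proof}

\subsection{Two criteria}

\begin{lemma}\label{uniform}
Let $L_0$ be an ample line bundle on $A$, of class $\ell_0$. There is an integer $c\geq0$ with the following property: if a coherent sheaf $\F$ satisfies $H^j(\F\otimes L_0^t)=0$ for all $j>0$ and $t\ge0$, then $\F\langle c\ell_0\rangle$ is GV.
\end{lemma}

\begin{proof}
Choose $L_1$ ample on $\hA$. Take a partial resolution $\mathcal V_g\to\dots\to\mathcal V_0$ of the Poincar\'e bundle in which $\mathcal V_j$ is a direct sum of copies of $(L_0\boxtimes L_1)^{-c_j}$, with $c_j\geq0$. Put $c=\max c_j$. The resolution is locally split, so it stays exact after restricting to $A\times\{\alpha\}$ and tensoring with $\F\otimes L_0^c$. Its terms then have no higher cohomology. Hence $\F\otimes L_0^c$ is IT(0).
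\end{proof}

For a sheaf $\F$ without higher cohomology, define $\E_\F$ by the triangle
\[
\E_\F\longrightarrow H^0(\F)\otimes\OO_A\longrightarrow\F\longrightarrow\E_\F[1].
\]
The next estimate is a variant of those in \cite{JP}, \cite{Ca} and \cite{It}.

\begin{lemma}\label{evaluation}
Let $\ell$ be a polarization, and let $t>b>0$ be rational numbers such that $\F\langle-t\ell\rangle$ and $\I_0\langle b\ell\rangle$ are GV. Then $\E_\F\langle s\ell\rangle$ is GV for $s=tb/(t-b)$. In particular, $\F$ is globally generated.
\end{lemma}

\begin{proof}
Let $\delta$ be the difference map. Then $\E_\F=p_{2*}(p_1^*\F\otimes\delta^*\I_0)$. Suppose that $c_1(L)-k^2s\ell$ is ample, and put $G=\mu_{k*}L$. Since $\mu_k^*G$ is a direct sum of translates of $L$, $G\langle-s'\ell\rangle$ is GV for some $s'>s$. We have
\[
H^j(\mu_k^*\E_\F\otimes L)=H^j\bigl(A\times A,\ (\F\boxtimes G)\otimes\delta^*\I_0\bigr).
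\]
By Lemma \ref{formal}(d),(e), the complex on the right is GV after twisting by $-\zeta$, where
\[
\zeta=t\,p_1^*\ell+s'p_2^*\ell-b\,\delta^*\ell .
\]
This class is ample, because $t>b$ and $(t-b)(s'-b)>b^2$. So the groups vanish for $j>0$. Taking $k=1$ and $L$ sufficiently ample shows that $\mathcal H^1(\E_\F)=0$, which is the last assertion.
\end{proof}

\subsection{Generation and multiplication maps}
The following is the generation criterion of \cite[\S3]{P2}, applied to a convolution. Compare \cite[Theorem 2.5]{PP1}. Define $\iota_\beta:\hA\to\hA\times\hA$ by $\iota_\beta(\alpha)=(\alpha,\beta-\alpha)$.

\begin{lemma}\label{generation}
Let $\F$ and $\G$ be sheaves on $A$. Assume that $\iota_\beta^*(\T(\F)\boxtimes\T(\G))$ is a direct sum of torsion free sheaves on integral subvarieties $Z_j\subset\hA$. If $S\subset\hA$ meets each $Z_j$ in a dense subset, then
\[
\bigoplus_{\alpha\in S}H^0(\F\otimes P_\alpha)\otimes H^0(\G\otimes P_{\beta-\alpha})
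\longrightarrow H^0(\F\otimes\G\otimes P_\beta)
\]
is surjective.
\end{lemma}

\begin{proof}
Put $\mathcal K=\delta_*(\F\boxtimes(\G\otimes P_\beta))$, so that $\T(\mathcal K)=\iota_\beta^*(\T(\F)\boxtimes\T(\G))$. By the K\"unneth formula and base change, the map in question is the sum of the evaluation maps
\[
H^0(\mathcal K\otimes P_\alpha)\longrightarrow H^0(\mathcal K\otimes k(0)).
\]
A linear form on the target is a morphism $\lambda:\mathcal K\to k(0)$. If it kills the image, then every composition $P_\alpha^{-1}\to\mathcal K\xrightarrow{\lambda} k(0)$ with $\alpha\in S$ is zero. Applying $\T$, the section $\T(\lambda)$ of $\T(\mathcal K)$ vanishes in the fibre at each point of $S$. The hypotheses force $\T(\lambda)=0$.
\end{proof}

\section{Generic vanishing for syzygies}

We use additive notation for line bundles when discussing positivity.

\subsection{A uniform regularity bound}
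In this subsection the morphism $a$ plays no role. Let $L$ be a line bundle, $V=H^0(L)$ and $R=\bigoplus_{q\geq0} H^0(L^q)$. For a graded $R$-module $T$, let $K_{i,q}(T)$ be the homology of the Koszul complex
\[
\Lambda^{i+1}V\otimes T_{q-1}\longrightarrow\Lambda^iV\otimes T_q\longrightarrow\Lambda^{i-1}V\otimes T_{q+1}.
\]
Property $N_p$ means that $K_{i,q}(R)=0$ for $i\le p$ and $q\ge2$ \cite{Gr}. If $L$ is globally generated, let $M_L$ be the kernel of $V\otimes\OO_X\to L$. There are exact sequences
\begin{equation}\label{wedge}
0\to\Lambda^iM_L\to\Lambda^iV\otimes\OO_X\to\Lambda^{i-1}M_L\otimes L\to0.
\end{equation}
Let $T=\bigoplus_{q\ge1}H^0(L^q\otimes B)$ for a line bundle $B$. If $H^1(L^q\otimes B)=0$ for $q\ge1$, these sequences give
\begin{equation}\label{koszul}
K_{i,q+1}(T)\cong H^1(\Lambda^{i+1}M_L\otimes L^q\otimes B)\qquad(q\ge1).
\end{equation}
For $B=\OO_X$ the same formula computes $K_{i,q+1}(R)$.

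\begin{theorem}[Bangere--Lacini \cite{BL}]\label{BL}
Let $H$ be an ample and globally generated line bundle on a smooth complex projective variety $X$ of dimension $n$. Then $K_X+mH$ has property $N_p$ for $m\ge n+1+p$.
\end{theorem}

We need two variants. Both follow by applying the theorem to a $\mathbb P^1$-bundle.

\begin{lemma}\label{variants}
Let $X$ and $H$ be as above, and let $C$ be a nef line bundle.

\noindent(a) $K_X+C+mH$ has property $N_p$ for $m\ge n+p+3$.

\noindent(b) Let $B$ be a line bundle such that $H+rB$ is ample and globally generated for some $r\ge1$. Let $L=K_X+B+C+mH$ with $m\ge n+p+4$, and let $T=\bigoplus_{q\ge1}H^0(L^q\otimes B)$. Then $K_{i,q}(T)=0$ for $i\le p$ and $q\ge3$, and also for $(i,q)=(0,2)$.
\end{lemma}

\begin{proof}
Let $B$ and $r$ be as in (b), and let $L=K_X+B+C+mH$ with $m\ge3$. Consider $\pi:Y=\mathbb P(\OO_X\oplus B)\to X$, with tautological class $h$. The line bundle $H'=rh+\pi^*H$ is ample and globally generated, because both $H$ and $H+rB$ are. We have
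\[
L':=K_Y+\pi^*C+mH'=\pi^*L+(mr-2)h .
\]
The section ring $R'$ of $L'$ has a second grading, by a weight $u\geq0$:
\[
R'_q=\bigoplus_{u=0}^{q(mr-2)}H^0(L^q\otimes B^u).
\]
The part of weight $0$ of its Koszul complex is the Koszul complex of $R$. Hence property $N_p$ for $L'$ implies property $N_p$ for $L$. Applying this with $(B,C)$ replaced by $(C+H,0)$ and $r\gg0$, and using Theorem \ref{BL} on $Y$, we obtain (a).

In the situation of (b), part (a) applied on $Y$ shows that $L'$, and hence $L$, has property $N_p$. The part of weight $1$ of the Koszul complex of $R'$ has terms
\[
(\Lambda^iV\otimes T_q)\ \oplus\ (T_1\otimes\Lambda^{i-1}V\otimes R_q),
\]
and the first summands form a subcomplex. This gives an exact sequence
\[
T_1\otimes K_{i,q-1}(R)\longrightarrow K_{i,q}(T)\longrightarrow K_{i,q}(R').
\]
The outer terms vanish in the stated range. For $(i,q)=(0,2)$ we use that $K_{0,1}(R)=0$.
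\end{proof}

Recall that a sheaf $\G$ is $e$-regular with respect to $H$ if $H^j(\G\otimes H^{e-j})=0$ for all $j>0$. We use Mumford's theorem on regularity in the form \cite[Theorem 1.8.5]{La}.

\begin{proposition}\label{regular}
Let $X$ be smooth and projective of pure dimension $n$, possibly disconnected. Let $H$ be ample and globally generated, let $p\geq0$, and put $m_0=n(n+p+4)$. Assume that either
\[
B=\OO_X\ \text{ and }\ i\le p+1,\qquad\text{or}\qquad B\text{ is ample and }i\le1 .
\]
If $L-K_X-B-m_0H$ is nef, then $L$ is $0$-regular, and $\Lambda^iM_L\otimes L^q\otimes B$ is $1$-regular for all $q\ge1$.
\end{proposition}

\begin{proof}
By Kodaira vanishing $L$ is $0$-regular, hence globally generated. Again by Kodaira vanishing,
\begin{equation}\label{kodaira}
H^j(L^q\otimes B\otimes H^{-t})=0\qquad(j>0,\ q\ge1,\ 0\le t\le n).
\end{equation}
This settles $i=0$. On a connected component, $M_L$ is the direct sum of the kernel bundle of that component and a trivial bundle. So we may assume that $X$ is connected.

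We must prove that $H^{t+1}(\Lambda^iM_L\otimes L^q\otimes B\otimes H^{-t})=0$ for $0\le t\le n-1$. By \eqref{wedge} and \eqref{kodaira}, this group vanishes if $i\le t$. If $i>t$ it is isomorphic to
\begin{equation}\label{group}
H^1(\Lambda^{i-t}M_L\otimes L^{q+t}\otimes B\otimes H^{-t}).
\end{equation}
We now use \eqref{koszul}. If $B$ is ample, only the case $i=1$, $t=0$ remains, and it follows from Lemma \ref{variants}(b). If $B=\OO_X$ and $t=0$, we use Lemma \ref{variants}(a). If $B=\OO_X$ and $t\ge1$, we apply Lemma \ref{variants}(b) with $(H,B,r,m)$ replaced by $(nH,-tH,1,n+p+4)$. The group \eqref{group} is then $K_{i-t-1,\,q+t+1}(T)$, which vanishes because $q+t+1\ge3$.
\end{proof}

\subsection{Theorem \ref{A}}
The exterior power $\Lambda^i\F$ of a complex is the antisymmetric direct summand of $\F^{\otimes i}$. Given a triangle $\F'\to\F\to\F''$, the complex $\Lambda^i\F$ is an iterated extension of the complexes $\Lambda^j\F'\otimes\Lambda^{i-j}\F''$. To see this, represent the triangle by a short exact sequence of bounded complexes of vector bundles and take the usual filtration.

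Let $L$ be a globally generated line bundle on $X$ without higher cohomology, and put $\E=\E_{a_*L}$. The evaluation map factors as $H^0(L)\otimes\OO_X\to a^*a_*L\to L$. The octahedral axiom gives a triangle
\begin{equation}\label{triangle}
a^*\E\longrightarrow M_L\longrightarrow\M_L\longrightarrow a^*\E[1].
\end{equation}
Here we use it to pass from $M_L$ to $\M_L$. For Theorem \ref{D} we will use it in the opposite direction.

Write $\nu_k:X_k\to X$ and $a_k:X_k\to A$ for the projections in \eqref{tower}, so that $a\nu_k=\mu_ka_k$. For a line bundle $L_0$ on $A$, flat base change and the projection formula give
\begin{equation}\label{change}
\M_{\nu_k^*N\otimes a_k^*L_0}\cong\nu_k^*\M_N\otimes a_k^*L_0 .
\end{equation}
The following statement contains Theorem \ref{A}.

\begin{theorem}\label{main}
Let $N,B$ be line bundles on $X$ and let $\xi,\eta\in\NS(A)_{\mathbb Q}$. Assume that
\[
B+a^*\eta\qquad\text{and}\qquad (N+a^*\xi)-(B+a^*\eta)-K_X
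\]
are nef. Let $q\ge1$, and assume that either $i\le1$ or $(B,\eta)=(\OO_X,0)$. Then
\[
a_*(\Lambda^i\M_N\otimes N^q\otimes B)\,\langle(i+q)\xi+\eta\rangle
\]
is GV.
\end{theorem}

\begin{proof}
We allow $X$ to be disconnected, of pure dimension $n$. By \eqref{change} and Lemma \ref{formal}(b), we may assume that $\xi=\eta=0$. Put
\[
\F=a_*(\Lambda^i\M_N\otimes N^q\otimes B).
\]
Fix a very ample line bundle $L_0$ on $A$, of class $\ell_0$. Let $c$ be as in Lemma \ref{uniform} and let $m_0=n(n+i+4)$. Set $e=1$ if $i\le1$, and $e=0$ otherwise. For any $k\geq1$, consider on $X_k$ the line bundles
\[
H=a_k^*L_0,\qquad L=\nu_k^*N\otimes H^{m_0+1},\qquad B'=\nu_k^*B\otimes H^e .
\]
Since $a_k$ is finite and $\nu_k$ is \'etale, Proposition \ref{regular} applies to them. Hence the sheaves
\[
\G_j=a_{k*}(\Lambda^jM_L\otimes L^q\otimes B'),\qquad 0\le j\le i,
\]
are $1$-regular with respect to $L_0$. By Lemma \ref{uniform}, each $\G_j\langle c\ell_0\rangle$ is GV.

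The sheaf $a_{k*}L$ is $0$-regular. Thus $\E=\E_{a_{k*}L}$ is a sheaf, and the maps
\[
H^0(a_{k*}L)\otimes H^0(L_0^t)\longrightarrow H^0(a_{k*}L\otimes L_0^t)
\]
are surjective for $t\geq0$. It follows that $H^j(\E\otimes L_0^t)=0$ for $j>0$ and $t\ge1$. So $\E\langle(c+1)\ell_0\rangle$ is GV.

By \eqref{triangle}, the complex $a_{k*}(\Lambda^i\M_L\otimes L^q\otimes B')$ is an iterated extension of direct summands of the complexes
\[
\G_{i-j}\otimes\E^{\otimes j}[j],\qquad 0\le j\le i .
\]
By Lemma \ref{formal}(a),(d), it is GV after twisting by $(i+1)(c+1)\ell_0$. On the other hand, \eqref{change} identifies it with $\mu_k^*\F\otimes L_0^{(i+q)(m_0+1)+e}$. Therefore
\[
\F\Bigl\langle\frac{(i+1)(c+1)+(i+q)(m_0+1)+e}{k^2}\,\ell_0\Bigr\rangle
\]
is GV. The numerator does not depend on $k$. Letting $k\to\infty$, we conclude by Lemma \ref{formal}(a).
\end{proof}

\section{Applications to syzygies}

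\subsection{Theorem \ref{D}}
Choose a rational number $b$ with $\beta(\ell)<b<t/(p+2)$, and put $s=tb/(t-b)$. Then $(p+1)s<t$. By Theorem \ref{main}, with $\xi=-t\ell$,
\[
a_*(\Lambda^i\M_L\otimes L^q)\,\langle-(i+q)t\ell\rangle
\]
is GV for all $i\ge0$ and $q\ge1$. In particular, Lemma \ref{evaluation} applies to $a_*L$. It shows that $\E\langle s\ell\rangle$ is GV, where $\E=\E_{a_*L}$. It also shows that $a_*L$ is globally generated, and therefore so is $L$.

Let $i\le p+1$ and $q\geq1$. By \eqref{triangle}, the sheaf $a_*(\Lambda^iM_L\otimes L^q)$ is an iterated extension of direct summands of the complexes
\[
\E^{\otimes j}\otimes a_*(\Lambda^{i-j}\M_L\otimes L^q),\qquad 0\le j\le i.
\]
The $j$-th of these is GV after twisting by $(js-(i-j+q)t)\ell$. The coefficient is at most $(p+1)s-t<0$, so all of them are IT(0). Hence $H^1(\Lambda^iM_L\otimes L^q)=0$, and \eqref{koszul} gives property $N_p$. \qed

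\subsection{Theorem \ref{E}}
Let $Y$ be an abelian variety. Since $f$ is flat, $\M_\omega$ is the kernel of $f^*E\to\omega$. So the kernel in the definition of $\mathcal S_i$ is $f_*(\Lambda^i\M_\omega\otimes\omega)$, which is GV by Theorem \ref{A}. The inclusion $\Lambda^{i+1}E\subset\Lambda^iE\otimes E$ splits, so $\mathcal S_i$ is a direct summand of that kernel. It is therefore GV, and hence nef by \cite[Theorem 4.1]{PP3}.

Let now $Y=\mathbb P^n$, and choose a finite surjective morphism $\varphi:A\to\mathbb P^n$ from an abelian variety. After composing $\varphi$ with a general automorphism, $X\times_{\mathbb P^n}A$ is smooth by Kleiman's theorem. The syzygy bundles of this covering of $A$ are the $\varphi^*\mathcal S_i$. They are nef by the first part, so the $\mathcal S_i$ are nef. \qed

\section{Application to Max Noether's theorem}

From now on $X$ is of general type. Since it contains no rational curves, $K_X$ is ample. We fix a polarization $\ell$ on $A$ and a rational $\epsilon>0$ such that $K_X-\epsilon a^*\ell$ is ample. We write
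\[
\F_m=a_*\omega_X^m,\qquad R_m^\alpha=H^0(\omega_X^m\otimes P_\alpha).
\]

\subsection{Recap on the Chen--Jiang decomposition}\label{CJ}
For $m\ge2$ the sheaf $\F_m$ is IT(0), so $\T(\F_m)$ is locally free. For $m=1$, Chen and Jiang \cite{CJ} proved that
\begin{equation}\label{decomposition}
\F_1=\bigoplus_jE_j,\qquad E_j\cong p_j^*\G_j\otimes P_{\tau_j}.
\end{equation}
Here $p_j:A\to A_j$ is a quotient with connected kernel, $\G_j$ is M-regular and $\tau_j$ is a torsion point. Consequently $\T(E_j)$ is a torsion free sheaf on a torsion translate $Z_j$ of $\widehat{A_j}\subset\hA$ (see \cite[\S6.2]{P2}).

In Section \ref{last} we also use the Hodge theoretic description of \eqref{decomposition}, due to Pareschi, Popa and Schnell \cite{PPS}. Let $U\subset a(X)$ be a small enough smooth Zariski open set over which $X\to a(X)$ is \'etale, and let $\V=(a_*\mathbb C)|_U$. Then $\F_1|_U=\omega_U\otimes\V$. The decomposition can be chosen so that it is induced by a decomposition $\V=\bigoplus_j\V_j$ of local systems, in which $\V_j$ is the pullback of a local system on an open subset of $p_j(a(X))$, tensored with a local system of rank one on $A$.

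\subsection{Theorem \ref{B}}

\begin{lemma}\label{multiply}
The multiplication map $H^0(\F_u\otimes\F_v\otimes P_\beta)\to R_{u+v}^\beta$ is surjective:

\noindent(a) for general $\beta$, if $u=1$ and $v\ge1$;

\noindent(b) for all $\beta$, if $u=2$ and $v\ge2$.
\end{lemma}

\begin{proof}
Put $\mathcal K=a_*(\M_{\omega_X^u}\otimes\omega_X^v)$. The triangle $\mathcal K\to\F_u\otimes\F_v\to\F_{u+v}$ shows that it suffices to prove $H^1(\mathcal K\otimes P_\beta)=0$. In case (a), $\mathcal K$ is GV by Theorem \ref{A}.

In case (b) we apply Theorem \ref{main} with $i=1$, $N=\omega_X^2$, $q=\lfloor v/2\rfloor$ and $\xi=-\epsilon\ell$. We take $(B,\eta)=(\OO_X,0)$ if $v$ is even, and $(B,\eta)=(\omega_X,-\epsilon\ell)$ if $v$ is odd. In both cases $\mathcal K$ is GV after twisting by a negative multiple of $\ell$. So it is IT(0).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\Gamma$ be either $\hA$ or its torsion subgroup. Say that $\beta\in\Gamma$ is \emph{$m$-good} if $R_m^\beta$ is spanned by the products $R_1^{\alpha_1}\cdots R_1^{\alpha_m}$ with $\alpha_i\in\Gamma$ and $\sum\alpha_i=\beta$.

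\emph{The case $m=2$.} Embed the torsion free sheaf $\T(E_i)\boxtimes\T(E_j)$ in a vector bundle on $Z_i\times Z_j$. The sheaf and the cokernel are both flat over a dense open subset of $\hA$, via the addition map. Moreover the general fibre of $Z_i\times Z_j\to\hA$ is empty or smooth. Hence, for general $\beta$, the complex $\iota_\beta^*(\T(E_i)\boxtimes\T(E_j))$ is a direct sum of torsion free sheaves on the components of $Z_i\cap(\beta-Z_j)$.

If $\beta\in\Gamma$, then $\Gamma$ is dense in this intersection. Indeed, for $\beta$ torsion it is a finite union of torsion translates of an abelian subvariety. Lemmas \ref{generation} and \ref{multiply}(a) now give a dense open set $U_2\subset\hA$ such that all points of $U_2\cap\Gamma$ are $2$-good.

\emph{The case $m=3$.} For general $\beta\in\Gamma$, each $\beta-Z_j$ meets $U_2$. Then $S=\Gamma\cap(\beta-U_2)$ is dense in each $Z_j$. As $\T(\F_2)$ is locally free, the same two lemmas give
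\[
R_3^\beta=\sum_{\alpha\in S}R_1^\alpha\cdot R_2^{\beta-\alpha}.
\]
So there is a dense open set $U_3$ such that all points of $U_3\cap\Gamma$ are $3$-good.

\emph{The case $m\ge4$.} By Lemmas \ref{generation} and \ref{multiply}(b), for every $\beta\in\hA$ and every dense subset $S\subset\hA$,
\begin{equation}\label{step}
R_m^\beta=\sum_{\alpha\in S}R_2^\alpha\cdot R_{m-2}^{\beta-\alpha}.
\end{equation}
Set $U_m=\hA$ for $m\ge4$. Given $\beta\in\Gamma$, take $S=\Gamma\cap U_2\cap(\beta-U_{m-2})$. By induction on $m$, it follows that $\beta$ is $m$-good.
\end{proof}

\begin{example}[The hypotheses are needed]\label{EL}
Following Ein and Lazarsfeld \cite{EL2}, let $X_0$ be the quotient of a product of three bielliptic curves by the diagonal involution. It is finite over a product of elliptic curves, and has singular points of type $\frac12(1,1,1)$. Every paracanonical form on $X_0$ pulls back to a form vanishing at the fixed points. For large even $m$, some $m$-canonical forms do not vanish there. Thus Theorem \ref{B} fails for the singular variety $X_0$. It also fails for a resolution of $X_0$, which is smooth with generically finite Albanese map.
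\end{example}

\section{Canonical embeddings of abelian covers}\label{last}

\subsection{Continuous global generation of the canonical bundle}
Theorem \ref{B} does not say that the canonical forms of $X_k$ separate the points in a fibre of $\nu_k$. For that we need the following fact.

\begin{proposition}\label{CGG}
For every $x\in X$, the set of $\alpha\in\hA$ such that some element of $R_1^\alpha$ is nonzero at $x$ is dense.
\end{proposition}

\begin{proof}
We keep the notation of \S\ref{CJ}. Let $E'$ be the sum of the $E_j$ with $A_j=A$, and let $\V'$ be the corresponding local system. Let $W\subset X$ be the closed set where $a^*E'\to\omega_X$ vanishes. The sheaf $E'$ is M-regular, hence continuously globally generated \cite{PP1}. So it suffices to show that $W$ is empty.

Let $\mathfrak h\subset\Lie A$ be the space of constant vector fields tangent to $a(X)$. Each $v\in\mathfrak h$ lifts to a meromorphic vector field $\tilde v$ on $X$, and these lifts commute. Let $\mathfrak g_x\subset\mathfrak h$ be the subspace of those $v$ such that $\tilde v$ is holomorphic at $x$.

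\smallskip
\emph{Step 1. For $v\in\mathfrak g_x$, the flow of $\tilde v$ preserves $W$ near $x$.}
Take a small analytic neighbourhood $\Omega$ of $a(x)$. The component of $a^{-1}(\Omega)$ containing $x$ defines a direct summand $\V_x$ of $\V|_{\Omega\cap U}$. Let $\pi:\V'\to\V_x$ be the projection. The local systems are unitary, so there is a morphism $\sigma:\V_x\to\V'$ on $\Omega\cap U$ with $\pi\sigma\pi=\pi$.

The sections of $\F_1$ are the holomorphic sections of $\omega_U\otimes\V$ which are locally square integrable on $A$. Since $\sigma$ has locally constant norm, it preserves this condition. Therefore the image of the stalk of $E'$ in the analytic stalk $\omega_{X,x}$ equals the image of the endomorphism of $\omega_{X,x}$ induced by $\pi\sigma$. Over $U$ this endomorphism acts on the sheets by constant matrices, so it commutes with the Lie derivative along $\tilde v$. Hence the ideal defined by $a^*E'\to\omega_X$ is stable under $\tilde v$ at $x$.

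\smallskip
\emph{Step 2. If $a^*E_j\to\omega_X$ is nonzero at $x$, then $\Lie(\ker p_j)\subset\mathfrak g_x$.}
Put $G=\ker p_j$. The support $a(X)$ of $E_j$ is $G$-invariant, so $G$ acts on its normalization $Z$. Suppose that, for some $v\in\Lie G$, the field $\tilde v$ has a pole along a prime divisor $D$ through $x$. At a general point of $D$, the map $X\to Z$ has the form $(y,w)\mapsto(y^e,w)$. The pole forces $e\ge2$, and it also forces the image of $D$ not to be $G$-invariant.

That image therefore dominates $p_j(a(X))$, so $\V_j$ has trivial monodromy around it. Thus the forms coming from $E_j$ are invariant under $y\mapsto\zeta y$, where $\zeta^e=1$. Such forms are divisible by $y^{e-1}dy$. So $a^*E_j\to\omega_X$ vanishes along $D$, and in particular at $x$. This is a contradiction.

\smallskip
\emph{Step 3.} Suppose that $W\ne\emptyset$, and choose $x\in W$ with $\dim\mathfrak g_x$ minimal. The map $a^*\F_1\to\omega_X$ is surjective, so some $a^*E_j\to\omega_X$ is nonzero at $x$. Since $x\in W$, the group $G=\ker p_j$ has positive dimension. By Step 2, $\Lie G\subset\mathfrak g_x$.

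The local orbit of $x$ under the lifts of $\Lie G$ has dimension $\dim G$. It is therefore Zariski dense in an irreducible component $F$ of $a^{-1}(a(x)+G)$. By Step 1, $F\subset W$. If $v\in\mathfrak h\smallsetminus\mathfrak g_x$, the polar set of $\tilde v$ contains $x$. It is invariant under the flows, since the lifts commute, and so it contains $F$. Hence $\mathfrak g_{x'}\subset\mathfrak g_x$ for all $x'\in F$, and equality holds by minimality.

Take $0\ne v\in\Lie G$. We have shown that $\tilde v$ is holomorphic near $F$ and tangent to $F$. Its flow acts on $F$ and on the ample line bundle $\omega_X|_F$. By Borel's fixed point theorem it has a fixed point on $F$. This is impossible, because $da(\tilde v)=v$ vanishes nowhere.
\end{proof}

\subsection{Theorem \ref{C}}
The Galois group of $\nu_k$ is $A[k]$, and its group of characters is $\hA[k]$. The decomposition into eigenspaces is
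\[
H^0(X_k,\omega_{X_k}^m)=\bigoplus_{\alpha\in\hA[k]}R_m^\alpha .
\]
The last assertion of the theorem follows from Theorem \ref{D}, because $K_{X_k}-\epsilon k^2a_k^*\ell$ is ample.

\smallskip
\emph{Proof of (a).} Choose $m\ge4$ such that $\omega_X^m$ is very ample. By Theorem \ref{B}, for sufficiently divisible $k$ the space $\nu_k^*H^0(\omega_X^m)$ lies in the image of $\mathrm{Sym}^mH^0(\omega_{X_k})$. So the canonical map of $X_k$ is an unramified morphism, and it separates points with distinct images in $X$.

Let $U_1\subset\hA$ be the open set where $\dim R_1^\alpha$ is minimal. The spaces $R_1^\alpha$ form a vector bundle on it. Hence
\[
\Sigma=\{(x,\alpha)\in X\times U_1\mid\text{some element of }R_1^\alpha\text{ is nonzero at }x\}
\]
is open. By Proposition \ref{CGG} it surjects onto $X$. Therefore, as $\alpha$ ranges over the torsion points, the open sets
\[
\{(x,\beta)\mid(x,\alpha)\in\Sigma\text{ and }(x,\alpha+\beta)\in\Sigma\}
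\]
cover $X\times\hA$. Finitely many $\alpha$ suffice, and we may assume that they lie in $\hA[k]$.

Now let two points over $x\in X$ differ by a nonzero $\gamma\in A[k]$. Choose a character $\beta\in\hA[k]$ which is nontrivial on $\gamma$. There are $\alpha\in\hA[k]$, $s\in R_1^\alpha$ and $s'\in R_1^{\alpha+\beta}$ with $s$ and $s'$ nonzero at $x$. The function $s'/s$ on $X_k$ takes different values at the two points.

\smallskip
\emph{Proof of (b).} For large $k$, the bundle $\omega_{X_k}^2$ is globally generated, by the last assertion of the theorem. By Kodaira vanishing and Mumford's theorem, the map
\begin{equation}\label{final}
H^0(\omega_{X_k}^2)\otimes H^0(\omega_{X_k}^{m-2})\longrightarrow H^0(\omega_{X_k}^m)
\end{equation}
is then surjective for $m\ge2n+4$.

Fix $m$ with $4\le m<2n+4$. Consider the set of $\beta\in\hA$ for which \eqref{step} holds with $S=\hA[k]$. It is open, being the locus where a map of vector bundles is surjective. These open sets grow when $k$ is replaced by a multiple, and they cover $\hA$ because the torsion points are dense. So they equal $\hA$ for sufficiently divisible $k$. For such $k$ the map \eqref{final} is surjective for all $m\ge4$. \qed

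\end{document}
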